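\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\kk}{\mathsf k}
\DeclareMathOperator{\vol}{vol}

\title[Angles in rank one lattices]{Angles in rank one lattices:\\ Poisson pair correlation and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The angles in a lattice acting on real hyperbolic space have an explicit pair correlation density, which is never Poisson. We show that no other rank one symmetric space behaves this way. For every lattice acting on complex, quaternionic or octonionic hyperbolic space, every orbit and every observer, the pair correlation of the angles is Poisson. In real hyperbolic space we prove the opposite extreme: at a generic base point, the pair correlation density determines the lattice and the point up to isometry. The first result rests on the equidistribution of unipotent flows, the second on algebraic independence.
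\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a rank one symmetric space of non-compact type, let $G$ be the identity component of its isometry group, and let $\G\subset G$ be a lattice. An observer at $z\in X$ looks at the points
\[
\cP_R:=\{p\in\G w: 0<d(z,p)\le R\}
\]
of an orbit. Their number is asymptotically proportional to the volume of the ball, and their directions equidistribute on the unit sphere of $T_zX$; see \cite{EM,GN}.

The behavior at the scale of the mean spacing is understood when $X$ is real hyperbolic. Boca, Pa\c{s}ol, Popa and Zaharescu \cite{BPPZ,BPZ} found the pair correlation density for the modular group. Kelmer and Kontorovich \cite{KK} treated all Fuchsian lattices, and Risager and S\"odergren \cite{RS} all dimensions. Marklof and Vinogradov \cite{MV} obtained all local statistics, and Zhang \cite{Zh} and Lutsko \cite{Lu} studied groups of infinite covolume. In this work the limit always depends on the group.

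Two questions remain. What is the law in the other rank one spaces? And how much of the lattice can be recovered from it? We answer both for the pair correlation.

Let $D=\dim X-1$, and let $\sigma(\e)$ be the proportion of the round sphere $S^D$ covered by a cap of radius $\e$. Write $v_z(p,p')$ for the Riemannian angle at $z$ between $p$ and $p'$, and put
\[
N_2(R,\e):=\#\{(p,p')\in\cP_R^2: p\ne p',\ v_z(p,p')<\e\}.
\]
Define the mean spacing $\e_R$ by $\sigma(\e_R)\,\#\cP_R=1$. For independent uniform directions, $N_2(R,\xi\e_R)/\#\cP_R$ would tend to $\xi^D$. Our main result is that this is the true limit whenever the curvature is not constant.

\begin{theorem}\label{main}
Suppose that $X$ is not a real hyperbolic space. Then for every lattice $\G$, all $z,w\in X$ and all $\xi>0$,
\[
\lim_{R\to\infty}\frac{N_2(R,\xi\e_R)}{\#\cP_R}=\xi^D .
\]
\end{theorem}

\begin{remark}
No arithmeticity, compactness or Diophantine condition is imposed, and there is no averaging over $z$ or $w$. It follows that the number of directions in a randomly placed cap of fixed mean $\lambda$ has variance tending to $\lambda$.
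\end{remark}

The same law holds on a range of scales on both sides of the mean spacing. Write $X=\mathbf H^n_\K$, where $\K$ denotes the complex numbers, the quaternions or the octonions and $n\ge2$. Normalize the curvature to lie in $[-4,-1]$, and set
\[
q=\dim_\R\K-1,\qquad m=(q+1)(n-1),\qquad h=m+2q .
\]
Then $D=m+q$ and $\e_R\asymp e^{-hR/D}$.

\begin{theorem}\label{scales}
Let $X$ be as in Theorem \ref{main} and fix $\kappa<\kappa_0:=4(m+q)/(3m+2q)$. If $R\to\infty$ and $\e\to0$ with $\e\ge e^{-\kappa R}$, then
\[
N_2(R,\e)\sim(\#\cP_R)^2\sigma(\e).
\]
\end{theorem}

Note that $h/D<\kappa_0<2$, since $4D^2-h(3m+2q)=m^2$.

\begin{remark}
These theorems concern two-point statistics only, and they come without a rate. We do not determine the higher correlations or the nearest neighbor distribution. These do not follow formally: directions in Euclidean affine lattices can have Poisson pair correlation without having a Poisson limit process \cite{EMV,KM}.
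\end{remark}

Now let $X=\mathbf H^n_\R$ be the hyperboloid in $\R^{n+1}$, so that $G=\mathrm{SO}_0(n,1)$. If $w$ has trivial stabilizer in $\G$, let $g_2(\,\cdot\,;\G,w)$ be the pair correlation density of \cite{RS}, taken with $z=w$. Let $\kk\subset\C$ be the algebraic closure of the field generated by the matrix entries of $\G$. We call $w$ \emph{$\G$-generic} if it is not a zero of any non-zero homogeneous polynomial over $\kk$ of degree at most $4$. Since $\kk$ is countable, this excludes only a countable union of proper algebraic subsets of $X$. Generic points have trivial stabilizer.

\begin{theorem}\label{rigid}
Let $n\geq 2$, let $\G\subset\mathrm{SO}_0(n,1)$ be any lattice, and let $w$ be $\G$-generic. Let $\G'\subset\mathrm{SO}_0(n',1)$ be a lattice, and $w'$ a point with trivial stabilizer in $\G'$. If $g_2(\,\cdot\,;\G',w')=g_2(\,\cdot\,;\G,w)$, then $n'=n$ and there is an isometry $P$ with $P\G'P^{-1}=\G$ and $Pw'=w$.
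\end{theorem}

Thus the pair correlation forgets the lattice entirely unless the curvature is constant, and in constant curvature it generically remembers everything. Theorem \ref{rigid} goes beyond \cite[Thm.\ 7.1]{RS}, where $g_2$ together with the covolume is shown to be equivalent to certain spectral data.

\begin{remark}
Some condition on $w$ is needed. Take the regular octagon with angles $\pi/4$ and its two standard side pairings, of which only one pairs opposite sides. The two groups give the same orbit of the center, and hence the same $g_2$. An isometry conjugating them and fixing the center would preserve the octagon and carry one pairing to the other, which is impossible.
\end{remark}

The idea behind Theorem \ref{main} is the following. On the sphere of radius $R$, the metric is stretched by $e^R$ in $m$ directions and by $e^{2R}$ in $q$ directions. A cap of mean size therefore corresponds to a long and exponentially thin tube, which contains on average a bounded number of orbit points. Such tubes cannot be handled individually. As in \cite{BPPZ,KK,RS}, we instead fix the pair $(w,Mw)$ and count observers $\g z$. In constant curvature each fixed $M$ contributes to the limit, whereas here only $M$ tending to infinity matter.

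The key observation is that the set of observers is \emph{thick}. It is essentially a bounded neighborhood of a large annulus in the $\K$-line through $w$ and $Mw$, centered at their midpoint. Ratner's theorem, in the uniform form of Dani and Margulis, counts orbit points in such a set unless the midpoint lies near an exceptional set of measure zero. A packing argument shows that few midpoints do.

Section \ref{prereq} collects background. In Section \ref{stab} we express the angle in coordinates adapted to the $\K$-line, and in Section \ref{vols} we bound the contribution of atypical pairs. Section \ref{counts} contains the equidistribution argument, and Section \ref{proofs} completes the proofs of Theorems \ref{main} and \ref{scales}. Theorem \ref{rigid} and a spectral consequence are proved in Section \ref{info}.

\subsection*{Notation}
Implied constants may depend on $X$, $\G$, $z$, $w$ and on fixed test functions. In Sections \ref{prereq}--\ref{proofs} we assume $q\ge1$.

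\section{Prerequisites}\label{prereq}

\subsection{$\K$-lines}
For the following facts see \cite[\S19]{Mo} and \cite{Go}. In polar coordinates the volume of $X$ is $\sinh^Dr\cosh^qr\,dr\,du$, where $du$ is the round measure. In particular a ball $B_R$ has volume $\sim ce^{hR}$.

Two distinct points lie on a unique \emph{$\K$-line} $\cL$. This is a totally geodesic real hyperbolic space of dimension $q+1$ and curvature $-4$. For $y\in X$ let $\zeta(y)$ be the nearest point of $\cL$, and let $\rho(y)=d(y,\cL)$. Both maps are $1$-Lipschitz. In polar coordinates $(r,\omega)\in[0,\infty)\times S^q$ for $\zeta$, the volume of $X$ projects to a constant multiple of
\begin{equation}\label{fermi}
\sinh^{m-1}\rho\,\cosh^{2q+1}\rho\;d\rho\,d\zeta,\qquad d\zeta=(\tfrac12\sinh2r)^q\,dr\,d\omega .
\end{equation}

The stabilizer of $\cL$ acts transitively on triples consisting of a point of $\cL$, a tangent $2$-plane to $\cL$ at that point, and a unit normal vector there. Hence any $y\in X$ and $p,p'\in\cL$ lie in a totally geodesic copy of $\mathbf H^2_\C$ in which $p,p',\zeta(y)$ lie on one complex line. There we use the unit ball model, with
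\[
\cosh d(x,x')=\frac{|1-\langle x,x'\rangle|}{\sqrt{(1-|x|^2)(1-|x'|^2)}} .
\]
Angles at the origin of this model are Euclidean.

\subsection{Subgroups}
Fix $o\in X$ with stabilizer $K$, and a one-parameter group $A=\{a_t\}$ translating a geodesic through $o$ with unit speed. Let $Z$ be the centralizer of $A$ in $K$, and let $A_1=\{a_t:|t|\le1\}$. Let $N$ and $\bar N$ be the horospherical groups which conjugation by $a_t$, $t>0$, expands and contracts. The Jacobian on $N$ is $e^{ht}$.

Let $\cL_o$ be the $\K$-line containing $Ao$, let $H$ be its stabilizer in $G$, and let $K_H=H\cap K$. Then $H=K_HAN_H$, where $N_H\cong\R^q$ is the center of $N$, and $K_H$ is transitive on the directions of $\cL_o$ at $o$. Fix a one-parameter subgroup $\{u_s\}\subset N_H$, normalized so that $\sinh d(o,u_so)=|s|$. The group $AN_H$ normalizes it. The curve $u_so$ is a horocycle in $\cL_o$, so its direction as seen from $o$ tends to a limit $\omega_\infty$ as $s\to+\infty$.

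\subsection{Counting and unfolding}
Normalize Haar measure on $G$ to project to the volume of $X$. Let $V=\vol(\G\backslash G)$, and let $\mu$ be the invariant probability measure on $\G\backslash G$. For all $y,y'\in X$ we have \cite{EM}
\begin{equation}\label{count}
\#\{\g\in\G:d(y,\g y')\le R\}\sim V^{-1}\vol B_R .
\end{equation}
Orbits of $\G$ are uniformly discrete. Hence, uniformly in $g\in G$ and $S\subset X$,
\begin{equation}\label{pack}
\#\{\g:g\g z\in S\}\ll\vol\{y:d(y,S)\le1\},
\end{equation}
and the same holds for $w$. If $\Phi$ is a $G$-invariant function on $X^3$, then
\begin{align}
\sum_{\g,\g'\in\G}\Phi(z,\g w,\g'w)&=\sum_{M\in\G}\sum_{\g\in\G}\Phi(\g z,w,Mw),\label{unf1}\\
\iint\Phi(z,p,p')\,dp\,dp'&=\iint\Phi(y,w,p')\,dy\,dp'.\label{unf2}
\end{align}
The second identity holds because $\int\Phi(y,p,p')\,dp'$ depends only on $d(y,p)$.

\subsection{Unipotent flows}
Call $x\in\G\backslash G$ \emph{generic} if $\{xu_s\}_{s\ge0}$ is equidistributed with respect to $\mu$. By Moore's ergodicity theorem almost every point is generic. We use the following uniform version of Ratner's theorem \cite{Ra}.

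\begin{theorem}[{Dani--Margulis \cite[Thm.\ 2]{DM}}]\label{DMthm}
If $x_j\to x$ with $x$ generic, and $S_j\to\infty$, then for every bounded continuous $\phi$,
\[
\frac1{S_j}\int_0^{S_j}\phi(x_ju_s)\,ds\to\int\phi\,d\mu .
\]
\end{theorem}

Let $\mathcal G$ be the set of $x$ such that $xg$ is generic for almost every $g\in H$. This set is $H$-invariant, and $\mu(\mathcal G)=1$ by Fubini's theorem. Since $AN_H$ preserves genericity, $xk$ is generic for almost every $k\in K_H$ whenever $x\in\mathcal G$.

\section{Stability}\label{stab}

For distinct points $y,p,p'$ we write throughout
\[
\ell=d(y,p),\qquad \ell'=d(y,p'),\qquad t=d(p,p'),\qquad \theta=v_y(p,p'),
\]
and we let $\zeta$ and $\rho$ refer to the $\K$-line through $p$ and $p'$.

\begin{lemma}\label{trig}
We have
\begin{gather}
\cosh\ell=\cosh\rho\,\cosh d(\zeta,p),\label{pyth}\\
\sinh^2t\,\cosh^2\rho=\sinh^2(\ell-\ell')+\sinh2\ell\,\sinh2\ell'\,\sin^2(\theta/2).\label{hav}
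\end{gather}
Moreover, if $\psi=v_p(y,p')<\pi/2$, then $\sinh\rho\le\sinh\ell\,\sin\psi$ and $v_p(\zeta,p')\le\psi$.
\end{lemma}

\begin{proof}
We work in the ball model of $\mathbf H^2_\C$. Put $y$ at the origin, and take the complex line to be $\{(\tanh\rho,\,c/\cosh\rho):|c|<1\}$. Let $p$ and $p'$ have parameters $c$ and $c'$. Then
\[
\cosh^2\ell=\frac{\cosh^2\rho}{1-|c|^2},\qquad \sinh^2t=\frac{|c-c'|^2}{(1-|c|^2)(1-|c'|^2)} .
\]
The first formula is \eqref{pyth}. Together they show that the Euclidean distance between $p$ and $p'$ is $\sinh t\cosh\rho/(\cosh\ell\cosh\ell')$. By the Euclidean law of cosines, its square also equals
\[
(\tanh\ell-\tanh\ell')^2+4\tanh\ell\tanh\ell'\sin^2(\theta/2).
\]
This gives \eqref{hav}.

For the last claim put $p$ at the origin, take the line $\{x_2=0\}$, and write $y=(x_1,x_2)$. Then $\zeta=(x_1,0)$ and $\sinh\rho=|x_2|\cosh\ell$, while $|x_2|\le\tanh\ell\,\sin\psi$. Orthogonal projection to the line does not increase the angle with $p'$.
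\end{proof}

From now on all limits are taken as
\begin{equation}\label{regime}
R\to\infty,\qquad \e\to0,\qquad \e e^{2R}\to\infty .
\end{equation}
We put
\[
t_0=\log(\e e^{2R}),\qquad r_0=\tfrac12\log(1/\e),\qquad \cM=\e^De^{2hR}=e^{ht_0}e^{2qr_0}.
\]
Both $t_0$ and $r_0$ tend to infinity, and $2r_0+t_0=2R$. Given $F\in C_c(\R^2\times(0,\infty))$ and $\beta\in C_c([0,\infty))$, define
\begin{equation}\label{Phi}
\Phi(y,p,p')=F(\ell-R,\ \ell'-R,\ \theta/\e)\,\beta(\rho),
\end{equation}
with the value $0$ if two of the points coincide. Let $(r,\omega,\rho)$ be the coordinates of $y$ relative to $\cL_o$ and $o$.

\begin{lemma}\label{stable}
There is $f\in C_c(\R\times\R\times S^q\times[0,\infty))$ such that, uniformly in $y$ and $t$,
\[
\Phi(y,a_{-t/2}o,a_{t/2}o)=f(t-t_0,\ r-r_0,\ \omega,\ \rho)+o(1).
\]
Furthermore, both functions vanish unless $|t-t_0|$, $|r-r_0|$ and $\rho$ are at most a constant $C$.
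\end{lemma}

\begin{proof}
Let $\tau=t-t_0$ and $s=r-r_0$. Let $\omega_1$ be the cosine of the angle between $\omega$ and the direction of $p'=a_{t/2}o$. The law of cosines in $\cL_o$ gives
\begin{equation}\label{cos}
\cosh2d(\zeta,a_{\mp t/2}o)=\cosh2r\cosh t\pm\omega_1\sinh2r\sinh t .
\end{equation}
On the support of $\Phi$ the variable $\rho$ is bounded, and \eqref{hav} shows that $\tau$ is bounded. By \eqref{pyth}, both expressions in \eqref{cos} are $\asymp e^{2R}$. Adding them shows that $s$ is bounded, and then $1\pm\omega_1\gg1$.

On any compact set of $(\tau,s,\omega,\rho)$ with $|\omega_1|<1$, the formulas \eqref{pyth}, \eqref{cos} and \eqref{hav} give, uniformly,
\[
\ell-R\to\alpha_+,\qquad\ell'-R\to\alpha_-,\qquad\theta/\e\to\vartheta:=2e^{\tau-\alpha_+-\alpha_-}\cosh\rho,
\]
where
\[
\alpha_\pm=s+\frac\tau2+\log\cosh\rho+\frac12\log\frac{1\pm\omega_1}2 .
\]
Take $f=F(\alpha_+,\alpha_-,\vartheta)\beta(\rho)$, extended by zero to $|\omega_1|=1$. On its support $\tau$ is bounded. Since $e^{2\alpha_+}+e^{2\alpha_-}=e^{2s+\tau}\cosh^2\rho$, it follows that $s$ is bounded and $1\pm\omega_1\gg1$ there. So both supports lie in one such compact set.
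\end{proof}

\section{Volume computations}\label{vols}

The next lemma shows that the observer usually lies within bounded distance of the $\K$-line through the pair. The factor $e^{-qY}$ is where constant curvature is excluded.

\begin{lemma}\label{tail}
Let $L\ge L'\ge0$, $Y\ge0$ and $\eta\ge e^{-2L'}$. Consider the pairs $p\ne p'$ which, for the observer $y=z$, satisfy
\[
L-1<\ell\le L,\qquad L'-1<\ell'\le L',\qquad\theta<\eta,\qquad\rho\ge Y .
\]
Both the number of such pairs in $(\G w)^2$ and their volume in $X^2$ are
\[
\ll e^{-qY}\eta^De^{h(L+L')}.
\]
\end{lemma}

\begin{proof}
Put $S=\eta e^{L+L'}$, so that $S\ge e^{L-L'}$. By \eqref{hav} we have $\sinh t\cosh\rho\ll S$. In view of \eqref{unf1} and \eqref{unf2}, we fix the pair and consider the observers $y$ with $j\le\rho<j+1$, for an integer $j>Y-1$. Such observers exist only if $\sinh t\ll Se^{-j}$. By \eqref{pyth},
\[
d(\zeta,p)\le r_1:=L-j+O(1),\qquad d(\zeta,p')\le r_2:=L'-j+O(1).
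\]

Parametrize the geodesic through $p$ and $p'$ so that these points have parameters $0$ and $t$. Let $\zeta$ be at distance $b$ from the geodesic, with foot at parameter $u$. Then
\[
b+u\le r_1+O(1),\qquad b+t-u\le r_2+O(1).
\]
Hence $\zeta$ lies within $\frac12(r_1+r_2-t)+O(1)$ of the point with parameter $\frac12(r_1-r_2+t)$. By \eqref{fermi}, the $1$-neighborhood of the set of these observers has volume
\[
\ll e^{hj}e^{q(L+L'-2j-t)}=e^{mj}e^{q(L+L')}e^{-qt}.
\]
By \eqref{pack}, this also bounds the number of observers in $\G z$.

For every $U>0$, the sum of $e^{-qt}$ over those $M$ for which $t=d(w,Mw)$ satisfies $0<\sinh t\le U$ is $\ll U^D$. This follows from \eqref{count} and $h-q=D$. The corresponding integral over $p'$ obeys the same bound. The total is therefore
\[
\ll\sum_{j>Y-1}e^{mj}e^{q(L+L')}(Se^{-j})^D\ll e^{-qY}\eta^De^{h(L+L')}.\qedhere
\]
\end{proof}

Pairs with one point close to the observer need a separate estimate.

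\begin{lemma}\label{cone}
Let $R\ge1$ and $0<\e<1$. The number of points of $\cP_R$ within angle $\e$ of a given direction at $z$ is
\[
\ll\e^De^{hR}\quad\text{if }\e\ge e^{-R},\qquad\qquad \ll R+(\e e^{2R})^q\quad\text{if }\e\le e^{-R}.
\]
\end{lemma}

\begin{proof}
A unit ball at distance $k$ from $z$ subtends an angle $O(e^{-k})$. So by \eqref{pack} the number is $\ll\sum_{k\le R+1}(\e+e^{-k})^De^{hk}$, which gives the first bound.

Suppose $\e\le e^{-R}$, and let $\cL$ be the $\K$-line through $z$ in the given direction. By the last part of Lemma \ref{trig}, applied with vertex $z$, the points in question lie within distance $1$ of the sector in $\cL$ with vertex $z$, opening $\e$ and radius $R$. This sector is covered by $\ll\sum_{k\le R}(1+(\e e^{2k})^q)$ unit balls.
\end{proof}

\section{Approximating counts by volumes}\label{counts}

\subsection{Annuli in $\K$-lines}
For $f\in C_c(\R\times S^q\times[0,\infty))$ and $T\ge1$, define a function on $X$ by $f_T(y)=f(r-T,\omega,\rho)$. For $x=\G g$ put
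\[
E_T(f;x)=e^{-2qT}\Big|\sum_{\g\in\G}f_T(g^{-1}\g z)-\frac1V\int_Xf_T(y)\,dy\Big| .
\]
By \eqref{fermi} and \eqref{pack}, for $f$ supported in a fixed compact set we have
\begin{equation}\label{Ebound}
E_T(f;x)\ll\|f\|_\infty,
\end{equation}
uniformly in $x$ and $T$. In the next proof we pass from unipotent orbits to spheres by averaging over a compact group, in the spirit of \cite[\S4]{EMM}.

\begin{proposition}\label{annuli}
If $x_j\to x\in\mathcal G$ and $T_j\to\infty$, then $E_{T_j}(f;x_j)\to0$.
\end{proposition}

\begin{proof}
By \eqref{Ebound} and the Stone--Weierstrass theorem we may assume that $f=f^0(s,\omega)\beta(\rho)$. Let $\chi(d(\cdot,\cdot))$ be a continuous non-negative kernel on $\cL_o$, of integral $1$ and supported at distances at most $\delta\le1$. Define
\[
\phi(\G g)=\sum_{\g\in\G}\chi\big(d(\zeta(g^{-1}\g z),o)\big)\,\beta\big(\rho(g^{-1}\g z)\big).
\]
This function is continuous, compactly supported and right $K_H$-invariant. Put $\bar\phi=\int\phi\,d\mu$. Unfolding and \eqref{fermi} give
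\[
\frac1V\int_Xf_T\,dy=\bar\phi\int_{\cL_o}f^0_T\,d\zeta .
\]

Write $x_j=\G g_j$, and define $\phi_j$ on $\cL_o$ by $\phi_j(go)=\phi(x_jg)$ for $g\in H$. With $y_\g=g_j^{-1}\g z$ we have
\[
\int_{\cL_o}f^0_{T_j}\phi_j\,d\zeta=\sum_\g(f^0_{T_j}*\chi)(\zeta(y_\g))\,\beta(\rho(y_\g)).
\]
Moving $\zeta$ by at most $\delta$ changes $r$ and $\omega$ by $O(\delta)$ on the support. So by uniform continuity and \eqref{pack}, the right-hand side differs from $\sum_\g f_{T_j}(y_\g)$ by at most $c(\delta)e^{2qT_j}$, where $c(\delta)\to0$ as $\delta\to0$. It remains to show that, for fixed $\delta$,
\begin{equation}\label{sph}
e^{-2qT_j}\int_{\cL_o}f^0_{T_j}\,(\phi_j-\bar\phi)\,d\zeta\to0 .
\end{equation}

Parametrize $\cL_o$ by $\zeta=ku_so$, with $k\in K_H$ and $s=\sinh r>0$. Then $d\zeta$ is the image of a constant multiple of $s^q(1+s^2)^{(q-1)/2}\,ds\,dk$. As $s\to\infty$ we have $r=\log2s+o(1)$ and $\omega=k\omega_\infty+o(1)$. Substituting $s=e^{T_j}\lambda$, we find that the left-hand side of \eqref{sph} is, up to $o(1)$, a constant multiple of
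\[
\int_{K_H}\int_0^\infty f^0(\log2\lambda,k\omega_\infty)\,\lambda^{2q-1}\big(\phi(x_jku_{e^{T_j}\lambda})-\bar\phi\big)\,d\lambda\,dk .
\]
For almost every $k$ the point $xk$ is generic, and $x_jk\to xk$. For such $k$, approximate the weight in $\lambda$ by step functions. Theorem \ref{DMthm} then shows that the inner integral tends to $0$. Dominated convergence gives \eqref{sph}.
\end{proof}

\subsection{Midpoints}
For $M\in\G$ let $t(M)=d(w,Mw)$. Choose $g_M\in G$ with
\[
g_Ma_{-t(M)/2}\,o=w,\qquad g_Ma_{t(M)/2}\,o=Mw,
\]
and put $x_M=\G g_M$. Fix compact neighborhoods of the identity $\Omega\subset N$ and $\bar\Omega\subset\bar N$, and set
\[
\cN_T=ZA_1\,(a_{-T/2}\,\Omega\,a_{T/2})\,(a_{T/2}\,\bar\Omega\,a_{-T/2}).
\]
Then $\vol\cN_T\asymp e^{-hT}$. Moreover, if $\mathcal O$ is a neighborhood of the identity in $G$, then $\cN_T\subset ZA_1\mathcal O$ for large $T$.

\begin{lemma}\label{mid}
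For every $C>0$, every $T\geq1$ and every closed set $B\subset\G\backslash G$,
\[
\#\{M\in\G:|t(M)-T|\le C,\ x_M\in B\}\ll_Ce^{hT}\mu(B\cN_T).
\]
\end{lemma}

\begin{proof}
The sets $a_{\mp T/2}\,\cN_T\,a_{\pm T/2}$ lie in a fixed compact set. So there is $C_1=C_1(C)$ such that, if $|t(M)-T|\le C$, every $g\in g_M\cN_T$ satisfies
\begin{equation}\label{ends}
d(ga_{-T/2}o,w)\le C_1,\qquad d(ga_{T/2}o,Mw)\le C_1 .
\end{equation}
The function $\nu(\G g)=\#\{\g:d(go,\g w)\le C_1\}$ is bounded, by \eqref{pack}. Unfolding gives
\[
V\int_{B\cN_T}\nu(xa_{-T/2})\,\nu(xa_{T/2})\,d\mu(x)=\sum_{M\in\G}\vol\{g\in G:\G g\in B\cN_T,\ \eqref{ends}\text{ holds}\}.
\]
The left-hand side is $\ll_C\mu(B\cN_T)$. Each $M$ counted in the lemma contributes at least $\vol\cN_T$ to the right-hand side.
\end{proof}

\subsection{Relating counts to volumes}

\begin{proposition}\label{smooth}
Let $F\in C_c(\R^2\times(0,\infty))$, and let $\ell,\ell',\theta$ refer to the observer $z$ and the pair $(\g w,\g'w)$ or $(p,p')$. In the limit \eqref{regime},
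\[
\sum_{\g,\g'\in\G}F\Big(\ell-R,\ell'-R,\frac\theta\e\Big)=\frac1{V^2}\iint F\Big(\ell-R,\ell'-R,\frac\theta\e\Big)\,dp\,dp'+o(\cM).
\]
\end{proposition}

\begin{proof}
It suffices to work along an arbitrary sequence of parameters $(R,\e)$ satisfying \eqref{regime}. Choose $\beta\in C_c([0,\infty))$ with $0\le\beta\le1$ and $\beta=1$ on $[0,Y]$. By Lemma \ref{tail}, inserting $\beta(\rho)$ changes both the sum and the integral by $O(e^{-qY}\cM)$. Since $Y$ is arbitrary, we may replace $F$ by the function $\Phi$ of \eqref{Phi}.

Let $f$ and $C$ be as in Lemma \ref{stable}, and write $f^\tau=f(\tau,\cdot)$. By \eqref{fermi} there is $I\in C_c(\R)$ with
\[
\int_Xf^\tau_{r_0}\,dy=e^{2qr_0}(I(\tau)+o(1))
\]
uniformly in $\tau$. Put $E_T(x)=\sup_\tau E_T(f^\tau;x)$. The functions $f^\tau$ form a compact family. So by \eqref{Ebound}, the functions $E_T$ are uniformly bounded and satisfy the conclusion of Proposition \ref{annuli}.

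By \eqref{unf1}, Lemma \ref{stable} and \eqref{pack},
\begin{align}
\sum_{\g,\g'}\Phi(z,\g w,\g'w)&=\sum_M\sum_\g\Phi\big(g_M^{-1}\g z,\ a_{-t(M)/2}o,\ a_{t(M)/2}o\big)\notag\\
&=e^{2qr_0}\sum_{|t(M)-t_0|\le C}\Big(\frac{I(t(M)-t_0)}V+O\big(E_{r_0}(x_M)\big)+o(1)\Big).\label{sumM}
\end{align}
The last sum has $O(e^{ht_0})$ terms. By \eqref{count},
\[
\sum_MI(t(M)-t_0)=\frac1V\int_XI(d(w,p')-t_0)\,dp'+o(e^{ht_0}).
\]
On the other hand, \eqref{unf2} and Lemma \ref{stable} give
\[
\iint\Phi(z,p,p')\,dp\,dp'=e^{2qr_0}\int_XI(d(w,p')-t_0)\,dp'+o(\cM).
\]
Since $\cM=e^{ht_0}e^{2qr_0}$, it remains to prove that for each $\delta>0$,
\begin{equation}\label{bad}
\#\{M:|t(M)-t_0|\le C,\ E_{r_0}(x_M)>\delta\}=o(e^{ht_0}).
\end{equation}

Let $B_i$ be the closure of $\bigcup_{T\ge i}\{x:E_T(x)>\delta\}$. By Proposition \ref{annuli}, the set $B_\infty=\bigcap_iB_i$ is disjoint from $\mathcal G$. Let $\mathcal O_i$ be compact neighborhoods of the identity which decrease to it. Since $ZA_1$ is compact, the closed sets $B_iZA_1\mathcal O_i$ decrease to $B_\infty ZA_1$. This set is also disjoint from $\mathcal G$, because $ZA_1\subset H$. Hence $\mu(B_iZA_1\mathcal O_i)\to0$ as $i\to\infty$.

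For fixed $i$ we eventually have $r_0\ge i$ and $\cN_{t_0}\subset ZA_1\mathcal O_i$. Lemma \ref{mid} then bounds the left-hand side of \eqref{bad} by $O(e^{ht_0}\mu(B_iZA_1\mathcal O_i))$. Letting $i\to\infty$ proves \eqref{bad}.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Proof of Theorem \ref{scales}}
Since $\kappa<2$, the conditions \eqref{regime} hold. Let $V_w=|\G_w|V$, where $\G_w$ is the stabilizer of $w$. Then $\#\cP_R\sim\vol B_R/V_w$, and $(\#\cP_R)^2\sigma(\e)\asymp\cM$.

Fix $Y\ge2$ and consider the pairs with
\begin{equation}\label{core}
R-Y\le\ell,\ell'\le R,\qquad\e/Y\le\theta<\e .
\end{equation}
In the variables $(\alpha,\alpha',\vartheta)=(\ell-R,\ell'-R,\theta/\e)$, the measure $\cM^{-1}dp\,dp'$ converges to a constant multiple of $e^{h(\alpha+\alpha')}\vartheta^{D-1}d\alpha\,d\alpha'\,d\vartheta$. We may therefore approximate the indicator function of \eqref{core} from above and below in Proposition \ref{smooth}. The set $\{\ell,\ell'\le R,\ \theta<\e\}$ has volume exactly $(\vol B_R)^2\sigma(\e)$. So the number of pairs in $(\G w)^2$ satisfying \eqref{core} is
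\[
\big(1+O(1/Y)+o(1)\big)\,V_w^{-2}(\vol B_R)^2\sigma(\e).
\]

We now bound the other pairs counted by $N_2(R,\e)$. By symmetry we may assume $\ell'\le\ell$. There are three cases.

\begin{enumerate}
\item If $\ell'\ge R-Y$ and $\theta<\e/Y$, apply Lemma \ref{tail} with $\eta=\e/Y$ and no restriction on $\rho$. Summing over integers $L,L'$ gives $O(Y^{-D}\cM)$ pairs.

\item If $r_0<\ell'<R-Y$, apply Lemma \ref{tail} with $\eta=\e$. This is allowed because $\e e^{2r_0}=1$. It gives $O(e^{-hY}\cM)$ pairs.

\item If $\ell'\le r_0$, there are $O(\e^{-h/2})$ choices for $p'$, and we apply Lemma \ref{cone} to each. For $\e\ge e^{-R}$ we get
\[
\ll\e^{-h/2}\e^De^{hR}\le e^{-hR/2}\cM
\]
pairs. For $e^{-\kappa R}\le\e\le e^{-R}$ we get
\[
\ll\e^{-h/2}(\e e^{2R})^q=\e^{-(3m+2q)/2}e^{-2DR}\cM
\]
pairs, which is $o(\cM)$ because $\kappa<\kappa_0$.
\end{enumerate}
Letting first $R\to\infty$ and then $Y\to\infty$ completes the proof.\qed

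\subsection{Proof of Theorem \ref{main}}
We have $\e_R\asymp e^{-hR/D}$ and $h/D<\kappa_0$. So Theorem \ref{scales} applies with $\e=\xi\e_R$, and
\[
\frac{N_2(R,\xi\e_R)}{\#\cP_R}\sim\frac{\sigma(\xi\e_R)}{\sigma(\e_R)}\to\xi^D.\qquad\qed
\]

\section{Geometric and spectral information in constant curvature}\label{info}

In this section $X=\mathbf H^n_\R$ has curvature $-1$, and $\cosh d(x,y)=-\langle x,y\rangle$ for the Lorentz form on $\R^{n+1}$. Let
\[
\mathcal D(\G,w)=\{d(w,Mw):M\in\G\},
\]
regarded as a set without multiplicities.

\subsection{From the density to the distances}
The following lemma refines the argument of \cite[\S7]{RS}, where the covolume is taken as given. It shows in particular that $g_2$ is never Poisson.

\begin{lemma}\label{read}
The function $g_2(\,\cdot\,;\G,w)$ is not $C^1$, and it determines $n$ and $\mathcal D(\G,w)$.
\end{lemma}

\begin{proof}
By \cite[Thms.\ 1.3 and 6.1]{RS}, we have $g_2(\xi)\sim(n-1)\xi^{n-2}$ as $\xi\to\infty$, which determines $n$, and
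\[
g_2(\xi)=c\sum_{M\ne1}f_{k\xi}(d(w,Mw)).
\]
Here $c,k>0$ depend on $n$ and the covolume, and $f_\xi(l)$ is the explicit function of \cite[\S4]{RS}. By \cite[Lemma A.6]{RS} and its proof, $\xi\mapsto f_\xi(l)$ is $C^1$ on $(0,\infty)$ except at two points. At $2\sinh(l/2)$ its derivative has a finite positive jump, and at $\sinh l$ its derivative tends to $+\infty$ from the left.

We check that the tail of the series is $C^1$. For $\xi<2\sinh(l/2)$,
\[
\xi^nf_\xi(l)=\Big(\int_{-1}^\lambda+\int_\alpha^1\Big)\frac{(1-y^2)^{n-2}}{(y+\coth l)^{n-1}}\,dy,
\]
where $\alpha=(1-\xi^2/\sinh^2l)^{1/2}$ and $\lambda=-(\xi^2\coth l+\alpha)/(1+\xi^2)$. These quantities satisfy
\[
\lambda+\coth l=\frac1{(\coth l+\alpha)\sinh^2l},\qquad1-\lambda^2=\xi^2(\lambda+\coth l)^2 .
\]
Let $\xi$ stay in a compact subset of $(0,\infty)$ and let $l$ be large. The integrand is $O(e^{-2(n-2)l})$ at $\alpha$ and $O(e^{-2(n-3)l})$ at $\lambda$. Also $\partial_\xi\alpha=O(e^{-2l})$ and $\partial_\xi\lambda=O(e^{-4l})$. Hence $\partial_\xi(\xi^nf_\xi(l))\ll e^{-2(n-1)l}$, which is summable over $\G$.

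It follows that $g_2'$ tends to $+\infty$ from the left exactly at the points $k^{-1}\sinh l$ with $0\ne l\in\mathcal D(\G,w)$. If $l_1$ is the least such $l$, the first point at which $g_2$ is not $C^1$ is $2k^{-1}\sinh(l_1/2)$. The ratio of $k^{-1}\sinh l_1$ to this point is $\cosh(l_1/2)$. This determines $l_1$, then $k$, and then $\mathcal D(\G,w)$.
\end{proof}

\subsection{From the distances to the lattice}
Theorem \ref{rigid} follows from Lemma \ref{read} and the next result. The use of generic position to decode unlabeled distances is familiar for finite Euclidean configurations \cite{BK,GTT}.

\begin{theorem}\label{dist}
Let $\G,\G'\subset\mathrm{SO}_0(n,1)$ be lattices, let $w$ be $\G$-generic, and let $w'\in X$ be arbitrary. If $\mathcal D(\G',w')=\mathcal D(\G,w)$, then there is an isometry $P$ with $P\G'P^{-1}=\G$ and $Pw'=w$.
\end{theorem}

\begin{proof}
By the Borel density theorem, both groups act irreducibly on $\C^{n+1}$. By Burnside's theorem, both therefore span $\mathrm M_{n+1}(\C)$.

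Let $\mathcal Q$ be the space of quadratic forms over $\kk$ in $n+1$ variables, and let $\mathcal V=\{Q(w):Q\in\mathcal Q\}\subset\C$. Genericity gives $\dim_\kk\mathcal V=\dim_\kk\mathcal Q$. Since $\G$ spans $\mathrm M_{n+1}(\kk)$, the numbers $\langle Mw,w\rangle$ span $\mathcal V$. By hypothesis they form the same set as the numbers $\langle M'w',w'\rangle$, $M'\in\G'$.

\emph{Step 1: $\G'$ can be conjugated into $\mathrm{GL}_{n+1}(\kk)$.}
Let $\mathcal A$ be the $\kk$-span of $\G'$. Choose $M_i\in\G'$ such that the vectors $M_iw'$ form a basis. The map
\[
B\mapsto\big(\langle BM_iw',M_jw'\rangle\big)_{i,j}=\big(\langle M_j^{-1}BM_iw',w'\rangle\big)_{i,j}
\]
embeds $\mathcal A$ in a finite power of $\mathcal V$. So $\mathcal A$ is a finite-dimensional $\kk$-algebra. Its elements therefore have eigenvalues, and hence traces, in $\kk$.

Choose a $\C$-basis of $\mathrm M_{n+1}(\C)$ inside $\G'$. The trace form is non-degenerate, so every element of $\mathcal A$ has coordinates in $\kk$ with respect to this basis. Thus $\mathcal A$ is a central simple algebra over the algebraically closed field $\kk$. By the Skolem--Noether theorem, $P\mathcal AP^{-1}=\mathrm M_{n+1}(\kk)$ for some $P\in\mathrm{GL}_{n+1}(\C)$.

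The bilinear forms invariant under $P\G'P^{-1}$ make up a line defined over $\kk$. After multiplying $P$ by a scalar and by an element of $\mathrm{GL}_{n+1}(\kk)$, we may therefore assume that $P$ preserves $\langle\cdot,\cdot\rangle$.

\emph{Step 2: we can arrange that $P$ is an isometry with $Pw'=w$.}
Put $x=Pw'$. Since $P\G'P^{-1}$ spans $\mathrm M_{n+1}(\kk)$, the products $x_ix_j$ with $i\le j$ span $\mathcal V$. By dimension they form a basis. Thus $x_ix_j=Q_{ij}(w)$ for linearly independent forms $Q_{ij}\in\mathcal Q$.

The quartic forms $Q_{11}Q_{jj}-Q_{1j}^2$ vanish at $w$, so they vanish identically. If $Q_{11}$ were squarefree it would divide $Q_{12}$, contradicting independence. So $Q_{11}=\varphi_1^2$ for a linear form $\varphi_1$, and then $Q_{1j}=\varphi_1\varphi_j$ for linear forms $\varphi_j$. Choosing the sign of $\varphi_1$ suitably, we obtain $x=Lw$ with $L\in\mathrm M_{n+1}(\kk)$. Since $\langle Lw,Lw\rangle=\langle w,w\rangle$, genericity shows that $L$ preserves the Lorentz form. Replacing $P$ by $L^{-1}P$, we have $Pw'=w$.

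An equality $\langle Mw,w\rangle=\langle PM'P^{-1}w,w\rangle$ now forces the two quadratic forms to coincide. Therefore
\begin{equation}\label{sym}
\{M+M^{-1}:M\in\G\}=\{P(M'+M'^{-1})P^{-1}:M'\in\G'\}.
\end{equation}
The matrices $M'+M'^{-1}$ span all self-adjoint matrices, so the real vectors $(M'+M'^{-1})w'$ span $\R^{n+1}$. By \eqref{sym}, $P$ maps these to real vectors. Hence $P$ is real. As $Pw'=w$, it is an isometry of $X$. From now on we replace $\G'$ by $P\G'P^{-1}$.

\emph{Step 3: $\G=\G'$.}
An isometry $M$ is loxodromic exactly when $M+M^{-1}$ has an eigenvalue larger than $2$. That eigenvalue is $2\cosh l$, where $l$ is the translation length, and its eigenspace meets $X$ in the axis. So by \eqref{sym} the two groups have the same axes, with the same translation lengths.

For large $l_0$, the axes of elements with translation length at most $l_0$ form a non-empty locally finite family, invariant under both groups. The stabilizer of this family is closed. Its identity component fixes the endpoints of all these axes, which are dense in $\partial X$, so it is trivial. Hence the group $\Lambda$ generated by $\G$ and $\G'$ is discrete.

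Call a geodesic \emph{good} if it passes through a point with trivial stabilizer in $\Lambda$. The pairs of endpoints of good geodesics form an open dense subset of $\partial X\times\partial X$. Suppose $M\in\G$ is loxodromic with good axis, and choose $M'\in\G'$ with the same axis and translation length. One of the elements $M'^{\pm1}M^{-1}\in\Lambda$ fixes the axis pointwise, and so is trivial. Thus $M\in\G'$.

Now let $M\in\G$ be arbitrary. The pairs $(g^-,g^+)$ of fixed points of loxodromic elements $g\in\G$ are dense in $\partial X\times\partial X$. So we can choose $g$ such that $(g^-,g^+)$ and $(g^-,Mg^+)$ both span good geodesics. For large $j$ the element $Mg^j$ is loxodromic, with fixed points tending to $g^-$ and $Mg^+$. Hence $g$ and $Mg^j$ lie in $\G'$, and so does $M$. This proves $\G\subset\G'$, and the reverse inclusion follows in the same way.
\end{proof}

\subsection{A spectral consequence}
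For a point $x$ of a closed manifold, let
\[
N_x(\lambda)=\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2,
\]
where the $\phi_j$ are orthonormal Laplace eigenfunctions with eigenvalues $\lambda_j$. This function determines the dimension, by the local Weyl law. On a hyperbolic manifold it also determines the lengths of the geodesic loops at $x$; see \cite[Thm.\ 7.1]{RS} and \cite{WWX}. Theorem \ref{dist} therefore gives the following.

\begin{corollary}
Let $\G\backslash\mathbf H^n_\R$ be a closed orientable hyperbolic manifold, and let $x$ be the image of a $\G$-generic point. Then $N_x$ determines the pointed manifold up to isometry among all pointed closed orientable hyperbolic manifolds.
\end{corollary}

The Laplace spectrum alone does not determine the manifold \cite{Vi,Su}, although it does so for a generic surface \cite{Wo}. Wyman and Xi \cite{WX} asked whether $N_x$ determines $x$ on a known manifold, and proved this for generic metrics. Coincidences at special points are constructed in \cite{BCDS,FKX}. In the corollary the manifold is arbitrary and unknown, and only the point is generic.

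\end{document}
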